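# Identity Testing for Depth-4 Circuits of Bounded Top Fan-in and Bounded Bottom Support

Claude

*Autonomous unpublished manuscript*

## Abstract

A polynomial has *support* $\tau$ if each of its monomials involves at most $\tau$ variables. Its degree is unrestricted. We prove the following results about such polynomials, all valid over every field.

1. For constant $k$ and $\tau$, there is an explicit polynomial-size hitting set for sums of $k$ products of polynomials of support $\tau$. The case $\tau=2$ answers a question of Dutta, Dwivedi and Saxena.
2. Given products of polynomials of bounded support that have bounded transcendence degree, a fixed monomial substitution preserves all algebraic relations among them, provided constantly many variables are kept alive.
3. If a variety is cut out by boundedly many polynomials of bounded support, then each maximal cell of its tropicalization is defined by linear equations in boundedly many coordinates.

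We start from a method of Chuyoon and Shpilka, who control sparse polynomials of bounded individual degree by showing that a generator hits their resultants. With no degree bound, resultants need not be sparse. We show that the *edge directions* of the relevant Newton polytopes are still sparse, and that this suffices.

## 1 Introduction

### 1.1 Background and Motivation

A *hitting set* for a class of polynomials is a set of points such that every nonzero member of the class is nonzero on one of them. Constructing small hitting sets is the black-box form of polynomial identity testing (PIT). Depth-4 circuits already capture much of the general problem [AV08], so a long line of work has studied depth-4 circuits of constant top fan-in. These compute polynomials of the form

$$F=\sum_{i=1}^{k}\prod_{j} f_{i,j},\tag{1}$$

where $k$ is constant and the factors $f_{i,j}$ are sparse.

Efficient tests for (1) usually assume a bound on the total or the individual degree of the factors. Dutta, Dwivedi and Saxena [DDS21] handled one case without such a bound, in which each factor is a sum of univariate polynomials. They left the next case open.

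**Question 1.1** ([DDS21]). Is there an efficient deterministic identity test for (1) when every factor is a sum of bivariate polynomials?

To see what a degree bound provides, consider the approach of Chuyoon and Shpilka [CS26]. They keep one variable alive and substitute a generator for the others. The factor structure survives if certain minors of Sylvester matrices stay nonzero. When the individual degree is bounded, these minors have bounded size, so they are sparse and the generator hits them. In the setting of Question 1.1 this last step fails.

**Example 1.2.** Let $f=w-\sum_j x_j$ and $g=w^D-\sum_j x_j^D$ over $\mathbb Q$, with $D\ge 3$. Both are sums of univariate polynomials. Up to sign, their resultant in $w$ is

$$\Big(\sum_{j=1}^n x_j\Big)^D-\sum_{j=1}^n x_j^D ,$$

which has $\binom{n+D-1}{D}-n$ monomials. Its Newton polytope, however, is a truncated simplex, and each edge of it is parallel to a vector with only two nonzero coordinates.

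A polynomial with sparse edge directions is easy to hit, however many monomials it has (Lemma 3.2). We show that the behavior in this example is general.

### 1.2 Our Results

**Definition 1.3.** Let $B$ be a set of variables. The *$B$-support* of a polynomial is the largest number of variables from $B$ that occur in one of its monomials. When $B$ is the set of all variables we speak of the *support*. We write $\Sigma^{[k]}\Pi\Sigma M_\tau$ for the class of polynomials (1) whose factors have support at most $\tau$.

Our main result answers Question 1.1, for every constant support.

**Theorem 1.4 (Hitting set).** *For all $k,\tau\ge1$ there is a constant $K$ with the following property. Over every field, the $n$-variate polynomials of degree at most $D$ in $\Sigma^{[k]}\Pi\Sigma M_\tau$ have an explicit hitting set of size at most $(n+1)^k(2nD+1)^{K+k}$.*

The theorem follows from a more general statement, which also allows more complicated factors.

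**Definition 1.5.** A polynomial $f\in\mathbb F[\mathbf x]$ is *$(c,\tau)$-simple* if it is the last member of a sequence $g_1,\dots,g_c$ with
$$g_j=\Phi_j(\mathbf x,g_1,\dots,g_{j-1}),$$
where each $\Phi_j\in\mathbb F[\mathbf x,s_1,\dots,s_{j-1}]$ has $\mathbf x$-support at most $\tau$. The dependence of $\Phi_j$ on $s_1,\dots,s_{j-1}$ is arbitrary.

The $(1,\tau)$-simple polynomials are those of support at most $\tau$. Any polynomial function of $c$ such polynomials is $(c+1,\tau)$-simple.

In Section 3 we define, for a parameter $K$ and a set $S\subseteq[n]$, a substitution $G_S$. It keeps the variables in $S$ alive and replaces each other variable by a fixed monomial in $K$ new variables.

**Theorem 1.6 (Preserving algebraic relations).** *For all $k,c,\tau\ge1$ there is a constant $K$ with the following property. Let $\mathbb F$ be any field. Let $T_1,\dots,T_m\in\mathbb F[\mathbf x]$ be products of $(c,\tau)$-simple polynomials, and suppose that their transcendence degree is at most $k$. Then for some $S$ of size at most $k$, the substitution $G_S$ is injective on $\mathbb F[T_1,\dots,T_m]$.*

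The main technical step is a structural theorem. A *normal* of a variety is a vector orthogonal to a maximal cell of its tropicalization (Definition 2.6). For a hypersurface whose coefficients have valuation zero, the nonzero normals are the edge directions of its Newton polytope.

**Theorem 1.7 (Normals are sparse).** *For all $a,\tau\ge1$ there is a constant $K$ with the following property. Consider a system of at most $a$ polynomials, each of $B$-support at most $\tau$. Let $V$ be an irreducible component of its zero set in the torus. Then every normal of $V$ has at most $K$ nonzero coordinates in $B$.*

**Remark 1.8.** The constants depend neither on the field nor on the degrees, but they are large. In Theorem 1.4 we get $K=2^{O(k)}$ for $\tau=1$ and $K=2^{2^{O(k)}}$ for $\tau=2$. In general $K$ is a tower of $\tau$ exponentials. As usual, if $|\mathbb F|\le 2nD$ then the hitting set lies in an extension field.

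### 1.3 Related Work

**Factors of bounded degree.** For linear factors, Saxena and Seshadhri [SS12] gave polynomial-size hitting sets over every field. For factors of degree at most $\delta$ in characteristic zero, Sylvester–Gallai theorems give polynomial-size hitting sets when $k=3$ [PS21, GOS25] and when $\delta=2$ [GOSSS26]. Guo and Wang [GW25] treat $k=3$ in every characteristic, under a squarefreeness assumption that they report was later removed by Guo. For all constant $k$ and $\delta$, [DDS21] gives a quasi-polynomial test in zero or large characteristic.

Degree $\delta$ implies support at most $\delta$, so Theorem 1.4 covers these classes. Our concern here is with factors of unbounded degree.

**Factors of unbounded degree.** For $\tau=1$, [DDS21] gives a polynomial-time white-box test and a black-box test running in time $s^{O(k\log\log s)}$ for circuits of size $s$. Both need zero or large characteristic. For $\tau\ge2$, the best earlier tests we know of are the subexponential ones for all constant-depth circuits, again in zero or large characteristic [LST21, AF22]. Recent work on sums of powers [ST26, KST26] allows unbounded top fan-in but concerns powering gates in place of general products.

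**Sparse factors of bounded individual degree.** Bisht and Volkovich [BV25] solved the case $k=2$ for such factors. Chuyoon and Shpilka [CS26] developed their method into algorithms for divisibility and factoring. We take our overall scheme from [CS26]: keep variables alive, substitute a generator for the rest, and reduce correctness to the survival of eliminants of boundedly many inputs. Their divisor bound, which reads the variable structure of factors off a Newton polytope, suggested looking at polytopes in place of sparsity. Their class of factors and ours are incomparable.

**Other ideas that we use.** The reduction from PIT to preserving transcendence degree is due to Beecken, Mittmann and Saxena [BMS13]. Agrawal, Saha, Saptharishi and Saxena [ASSS16] applied it to products of linear forms using the Jacobian, which restricts the characteristic. Our generator combines ideas of Klivans and Spielman [KS01] and Shpilka and Volkovich [SV09].

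Isolating a vertex by controlling the directions of faces is a familiar technique; see, e.g., [GTV21]. Studying eliminants through tropical varieties goes back to Sturmfels and Tevelev [ST08]. The induction in Section 4 resembles Weyl differencing and Bergelson's PET induction [Ber87].

### 1.4 Proof Overview

**Reducing to one coefficient.** Suppose that $T_1,\dots,T_r$ are algebraically independent. Split the variables as $\mathbf x=(\mathbf w,\mathbf z)$, with $|\mathbf w|=r$, so that the $T_i$ are independent over $\mathbb F(\mathbf z)$. Each $w_\ell$ then satisfies a polynomial equation with coefficients in $\mathbb F[\mathbf z,T_1,\dots,T_r]$.

Suppose the leading coefficients of these equations survive a substitution for $\mathbf z$. Then the system $T_i=U_i$ remains solvable in $\mathbf w$ for generic $\mathbf U$, so the $T_i$ remain independent. It is therefore enough to hit one polynomial in $\mathbf z$ for each $\ell$. We do so by showing that its edge directions are sparse.

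**From products to a few factors.** The valuation of a product is a linear function of the valuations of its factors. Each edge direction in question is therefore a normal of the graph of all the factors. A dimension count shows that it is already a normal of the graph of $r+1$ of them. At this point the number of factors no longer matters, and Theorem 1.7 applies.

**Why normals are sparse.** We add the equations one at a time. Suppose the last polynomial $g$ behaves, near a point of the variety defined by the other equations, like a monomial in many variables. Split these variables into $\tau+1$ large blocks, and consider the "cubes" obtained by changing any subset of the blocks while staying on the variety.

Every monomial of $g$ misses a block, so the alternating sum of $g$ over a cube is zero. The alternating sum of a monomial is a product over the blocks, so the part of the monomial in some block must keep a constant valuation. This gives a dense normal of the variety of cubes. With respect to that block, the variety of cubes is defined by a simpler system, which contradicts the induction hypothesis. The balancing condition then transfers the bound from the graph of $g$ to its zero set.

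### 1.5 Organization

Section 2 collects the background. Section 3 defines the generator. Section 4 proves Theorem 1.7, and Section 5 deduces Theorems 1.6 and 1.4. Section 6 lists open problems.

## 2 Preliminaries

The *Newton polytope* of a nonzero polynomial is the convex hull of its exponent vectors. For a real vector $e$ and a set $B$ of coordinates, $\|e\|_B$ is the number of $j\in B$ with $e_j\ne0$. For a polyhedron $\sigma$, we write $\operatorname{dir}\sigma$ for the linear span of the differences of its points.

### 2.1 Algebraic Independence

**Lemma 2.1** (cf. [BMS13]). *Let $T_1,\dots,T_m\in\mathbb F[\mathbf x]$, and let $\varphi$ be an $\mathbb F$-algebra homomorphism from $\mathbb F[\mathbf x]$ to a polynomial ring. If the $\varphi(T_i)$ have the same transcendence degree as the $T_i$, then $\varphi$ is injective on $\mathbb F[T_1,\dots,T_m]$.*

*Proof.* The kernel is a prime ideal. The quotient of a finitely generated domain by a nonzero prime ideal has strictly smaller transcendence degree. ∎

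### 2.2 Tropical Varieties

Fix an algebraically closed field $\Omega\supseteq\mathbb F$ with a surjective valuation $v:\Omega^*\to\mathbb R$ that is zero on $\mathbb F^*$. The field of Hahn series $\overline{\mathbb F}((t^{\mathbb R}))$ will do.

A *variety* is an irreducible closed subset $X$ of a torus $(\Omega^*)^N$. Its *tropicalization* is
$$\operatorname{Trop}X=\{v(p):p\in X\}\subseteq\mathbb R^N,$$
where $v$ is applied to each coordinate.

Let $h_1,\dots,h_m$ be polynomials, none identically zero on $X$. Their *graph over $X$* is the set of points $(p,h_1(p),\dots,h_m(p))$ with $p\in X$ and all $h_j(p)\neq0$. It is a variety of the same dimension as $X$.

We use two standard theorems, both valid in every characteristic.

**Theorem 2.2** ([MS15, Theorems 3.2.3 and 3.3.5]). *Let $X$ be a variety of dimension $d$. Then $\operatorname{Trop}X$ is the support of a finite polyhedral complex whose maximal cells all have dimension $d$.*

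*The complex is balanced. That is, let $\rho$ be a cell of dimension $d-1$. Each maximal cell containing $\rho$ determines a ray in $\mathbb R^N/\operatorname{dir}\rho$, and one can choose nonzero vectors on these rays whose sum is zero.*

**Theorem 2.3** (Kapranov; see [MS15, Section 3.1]). *Let $E$ be a nonzero polynomial with coefficients in $\mathbb F$. The set of valuations of the zeros of $E$ in the torus is the union of the inner normal cones of the edges of the Newton polytope of $E$.*

We also need the following well-known density statement.

**Lemma 2.4.** *Let $X^\circ$ be a nonempty Zariski-open subset of a variety $X$. Then $X^\circ$ is dense in $X$ for the topology defined by $v$. In particular, $\operatorname{Trop}X=\{v(p):p\in X^\circ\}$.*

*Proof.* Let $p\in X$. Evaluation at $p$ extends to a place of the function field $\Omega(X)$ with values in $\Omega$. Composing this place with $v$ gives a valuation on $\Omega(X)$ that extends $v$, and in which each $x_j-p_j$ has value larger than every real number.

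So for every $R\in\mathbb R$, some valued extension of $\Omega$ contains a point of $X^\circ$ with $v(x_j-p_j)>R$ for all $j$. Algebraically closed nontrivially valued fields are model complete [Rob56], so such a point exists over $\Omega$. The last assertion follows because $v$ is locally constant on $\Omega^*$. ∎

**Corollary 2.5.** *Let $\mu$ be a map between tori whose coordinates are monomials, and let $A$ be its matrix of exponents. If $X$ is a variety and $Y$ is the closure of $\mu(X)$, then $\operatorname{Trop}Y=A(\operatorname{Trop}X)$.*

*Proof.* The set $\mu(X)$ contains a nonempty open subset of $Y$. Apply Lemma 2.4. ∎

**Definition 2.6.** A vector $e\in\mathbb R^N$ is a *normal* of a variety $X\subseteq(\Omega^*)^N$ if $\operatorname{Trop}X$ contains a polyhedron of dimension $\dim X$ on which $\langle e,\cdot\rangle$ is constant.

## 3 Generator Construction

Fix $K\geq1$ and a prime $q$ with $n<q\le 2n$. Let $\Gamma$ be the $K\times n$ integer matrix with entries
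$$\Gamma_{i,j}=(j^{\,i-1}\bmod q)\in\{0,\dots,q-1\}.$$
Any $K$ or fewer columns of $\Gamma$ are linearly independent over $\mathbb R$, since they contain a Vandermonde minor that is nonzero modulo $q$.

**Definition 3.1.** For $S\subseteq[n]$, let $G_S$ be the substitution

$$x_j\mapsto x_j\quad(j\in S),\qquad\qquad x_j\mapsto\prod_{i=1}^K y_i^{\Gamma_{i,j}}\quad(j\notin S).$$

We need only one property of this substitution.

**Lemma 3.2.** *Let $h$ be a nonzero polynomial in the variables outside $S$. Suppose that every edge of its Newton polytope is parallel to a vector with at most $K$ nonzero coordinates. Then $G_S(h)\neq0$.*

*Proof.* Let $P$ be the Newton polytope of $h$. The points $\alpha\in P$ for which $\Gamma\alpha$ is lexicographically largest form a face of $P$, and $\Gamma$ is constant on this face. No edge direction of $P$ lies in $\ker\Gamma$, so the face has no edges and is a single vertex $\alpha$. The monomial $\mathbf y^{\Gamma\alpha}$ of $G_S(h)$ therefore comes from exactly one monomial of $h$, and it does not cancel. ∎

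**Remark 3.3.** The live variables are needed. When $n>K$, the substitution $G_\emptyset$ annihilates a nonzero difference of two monomials, and such a difference lies in $\Sigma^{[2]}\Pi\Sigma M_1$.

## 4 Normals Are Sparse

In this section we prove Theorem 1.7. All polynomials have coefficients in $\Omega$, and all zero sets are taken in the torus.

**Definition 4.1.** A system of polynomials has *type $(\tau,a,b)$ with respect to $B$* if it consists of at most $a$ polynomials of $B$-support at most $\tau$, together with at most $b$ polynomials of $B$-support at most $\tau-1$.

For $\tau\ge1$ and $a,b\ge0$, define $\kappa(\tau,a,b)$ by

$$\kappa(1,0,b)=0,\qquad \kappa(\tau,0,b)=\kappa(\tau-1,b,0)\quad(\tau\ge2),$$

$$\kappa(\tau,a+1,b)=2(\tau+1)\Big(\kappa\big(\tau,\,a,\,2^{\tau+1}(a+b)\big)+1\Big).$$

Theorem 1.7 is the case $b=0$ of the next statement.

**Proposition 4.2.** *Let $V$ be an irreducible component of the zero set of a system of type $(\tau,a,b)$ with respect to $B$. Then $\|e\|_B\le\kappa(\tau,a,b)$ for every normal $e$ of $V$.*

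*Proof.* We use induction on $\tau$, and for fixed $\tau$ on $a$. The parameter $b$, the number of variables $N$ and the set $B$ are arbitrary throughout.

If $\tau=1$ and $a=0$, then no polynomial of the system involves $B$. Hence $V=V_0\times(\Omega^*)^B$ for some variety $V_0$, and $\operatorname{Trop}V=\operatorname{Trop}V_0\times\mathbb R^B$. So every normal vanishes on $B$. If $\tau\ge2$ and $a=0$, then the system has type $(\tau-1,b,0)$, and the induction hypothesis applies.

Now consider a system of type $(\tau,a+1,b)$. Write it as $\mathcal S\cup\{g\}$, where $\mathcal S$ has type $(\tau,a,b)$ and $g$, possibly zero, has $B$-support at most $\tau$. Put
$$b'=2^{\tau+1}(a+b),\qquad\kappa'=\kappa(\tau,a,b').$$
Let $W$ be an irreducible component of the zero set of $\mathcal S$ that contains $V$, and let $d=\dim W$.

If $g$ vanishes on $W$, then $V=W$. Since $\mathcal S$ also has type $(\tau,a,b')$, induction gives $\|e\|_B\le\kappa'$ and we are done.

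Otherwise $\dim V=d-1$. Let $\widehat W\subseteq(\Omega^*)^{N+1}$ be the graph of $g$ over $W$, and fix a polyhedral complex on $\operatorname{Trop}\widehat W$ as in Theorem 2.2. Put $\mathbf u=(0,\dots,0,1)$. Call a cell $\sigma$ *vertical* if $\mathbf u\in\operatorname{dir}\sigma$.

**Claim 4.3.** *If $\sigma$ is a maximal cell that is not vertical, then $\|\hat e\|_B<(\tau+1)(\kappa'+1)$ for every $\hat e\in(\operatorname{dir}\sigma)^\perp$.*

**Claim 4.4.** *For every normal $e$ of $V$ there are maximal cells $\sigma_1,\sigma_2$, neither of them vertical, such that $(e,0)\in(\operatorname{dir}\sigma_1)^\perp+(\operatorname{dir}\sigma_2)^\perp$.*

The two claims give $\|e\|_B\le2(\tau+1)(\kappa'+1)=\kappa(\tau,a+1,b)$, which completes the induction. We prove them in the next two subsections. ∎

### 4.1 Cells That Are Not Vertical

*Proof of Claim 4.3.* Since $\sigma$ is not vertical, some vector in $(\operatorname{dir}\sigma)^\perp$ has a nonzero last coordinate. A generic vector of this space has a nonzero last coordinate, and it is nonzero wherever any vector of the space is nonzero. So it suffices to treat vectors of the form $\hat e=(e,-1)$. For such a vector,

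$$\lambda-\langle e,\xi\rangle\ \text{ is constant for }(\xi,\lambda)\in\sigma.\tag{2}$$

Suppose that $\|e\|_B\ge(\tau+1)(\kappa'+1)$. Choose disjoint blocks $B_0,\dots,B_\tau\subseteq B$, each of size $\kappa'+1$, such that $e_j\ne0$ for every $j$ in their union.

**The variety of cubes.** By Lemma 2.4 there is a point $p\in W$ such that

- $g(p)\ne0$ and $(v(p),v(g(p)))$ lies in the relative interior of $\sigma$, and
- $p$ lies on no other component of the zero set of $\mathcal S$.

Introduce new variables $\mathbf z=(z_j)$, indexed by $B_0\cup\dots\cup B_\tau$. For $I\subseteq\{0,\dots,\tau\}$, let $p_I(\mathbf z)$ be obtained from $p$ by replacing $p_j$ with $z_j$ for all $j\in\bigcup_{i\in I}B_i$. Consider the system

$$f(p_I(\mathbf z))=0\qquad\big(f\in\mathcal S,\ I\subseteq\{0,\dots,\tau\}\big).\tag{3}$$

It has at most $b'$ equations, and it has the trivial solution $\mathbf z^0$ given by $z^0_j=p_j$. Let $Z$ be an irreducible component of its zero set that passes through $\mathbf z^0$.

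Each set $p_I(Z)$ is irreducible, lies in the zero set of $\mathcal S$, and contains $p$. By the choice of $p$, it lies in $W$.

**The type of the system (3).** Fix $i\in\{0,\dots,\tau\}$. We show that (3) is equivalent to a system of type $(\tau,a,b')$ with respect to $B_i$.

An equation of (3) has $B_i$-support at most $\tau-1$ if $i\notin I$, or if $f$ has $B$-support at most $\tau-1$. For each of the at most $a$ remaining polynomials $f\in\mathcal S$, keep the equation $f(p_{\{i\}}(\mathbf z))=0$. Replace each other equation with $i\in I$ by
$$f(p_I(\mathbf z))-f(p_{\{i\}}(\mathbf z))=0 .$$
A monomial of $f$ that has $\tau$ variables in $B_i$ has no variable in any other block, so it cancels in this difference. The difference therefore has $B_i$-support at most $\tau-1$.

By the induction hypothesis,

$$\|e'\|_{B_i}\le\kappa'\qquad\text{for every normal }e'\text{ of }Z\text{ and every }i.\tag{4}$$

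**A normal that violates (4).** None of the polynomials $g(p_I(\mathbf z))$ vanishes at $\mathbf z^0$. Let $\widehat Z$ be their graph over $Z$. We write the points of $\operatorname{Trop}\widehat Z$ as $(\zeta,(\lambda_I)_I)$.

The trivial solution gives the point with $\zeta=\zeta^0:=v(\mathbf z^0)$ and all $\lambda_I=\lambda^0:=v(g(p))$. By Theorem 2.2, this point lies in a polyhedron $\pi\subseteq\operatorname{Trop}\widehat Z$ of dimension $\dim Z$. We may take $\pi$ to be as small as we like.

Every point of $\pi$ comes from some $\mathbf z\in Z$. For each $I$, the point $\big(v(p_I(\mathbf z)),\lambda_I\big)$ lies in $\operatorname{Trop}\widehat W$ and is close to $(v(p),\lambda^0)$. The latter point is in the relative interior of the maximal cell $\sigma$. So if $\pi$ is small enough, all these points lie in $\sigma$. Then (2) gives, throughout $\pi$,

$$\lambda_I=\lambda^0+\sum_{i\in I}L_i(\zeta),\qquad\text{where }L_i(\zeta)=\sum_{j\in B_i}e_j(\zeta_j-\zeta^0_j).\tag{5}$$

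Each monomial of $g$ has at most $\tau$ variables in $B$, so it misses one of the $\tau+1$ blocks. Hence

$$\sum_{I\subseteq\{0,\dots,\tau\}}(-1)^{|I|}\,g(p_I(\mathbf z))=0 .$$

It follows that the minimum of the $\lambda_I$ is attained at least twice. If all the $L_i(\zeta)$ were nonzero, then by (5) the minimum would be attained only at $I=\{i:L_i(\zeta)<0\}$. So at every point of $\pi$, some $L_i$ vanishes. Since $\pi$ is convex, a single $L_i$ vanishes on all of $\pi$.

By (5), the projection to $\zeta$ is injective on $\pi$. Its image is thus a polyhedron of dimension $\dim Z$ in $\operatorname{Trop}Z$, on which $L_i=0$. So the vector that equals $e$ on $B_i$ and is zero elsewhere is a normal of $Z$. It has $\kappa'+1$ nonzero coordinates in $B_i$, contradicting (4). ∎

### 4.2 From the Graph to the Zero Set

*Proof of Claim 4.4.* Let $\pi\subseteq\operatorname{Trop}V$ be a polyhedron of dimension $d-1$ on which $\langle e,\cdot\rangle$ is constant. Let $\operatorname{pr}:\mathbb R^{N+1}\to\mathbb R^N$ delete the last coordinate.

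Consider the sets $\pi\cap\operatorname{pr}(\rho)$, where $\rho$ ranges over the cells of $\operatorname{Trop}\widehat W$. Choose $\xi\in\pi$ outside all those that have dimension less than $d-1$. Then

$$\operatorname{pr}(\operatorname{dir}\rho)\supseteq\operatorname{dir}\pi\qquad\text{for every cell }\rho\text{ that meets the line }\{\xi\}\times\mathbb R.\tag{6}$$

**The fiber over $\xi$.** The set $\Lambda=\{\lambda:(\xi,\lambda)\in\operatorname{Trop}\widehat W\}$ is a finite union of closed intervals.

It is bounded below, because the valuation of $g$ is at least the smallest valuation of its terms, which depends only on $\xi$.

It is not bounded above. Indeed, take $p\in V$ with $v(p)=\xi$, so that $g(p)=0$. By Lemma 2.4 there are points $p'\in W$ with $g(p')\neq0$ arbitrarily close to $p$. Those close enough to $p$ have $v(p')=\xi$, and $v(g(p'))$ becomes arbitrarily large.

So $\Lambda$ has a connected component $[\lambda_0,\infty)$. Put $P=(\xi,\lambda_0)$. For all small $\varepsilon>0$,

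$$P+\varepsilon\mathbf u\in\operatorname{Trop}\widehat W\qquad\text{and}\qquad P-\varepsilon\mathbf u\notin\operatorname{Trop}\widehat W.\tag{7}$$

**The cell containing $P$.** By (7), some maximal cell $\sigma_0$ contains a segment from $P$ to $P+\varepsilon\mathbf u$. This cell is vertical and has dimension $d$, so (6) gives $\operatorname{dir}\sigma_0=\operatorname{dir}\pi\times\mathbb R$. In particular, $(e,0)$ is orthogonal to $\operatorname{dir}\sigma_0$.

Let $\rho$ be the cell that has $P$ in its relative interior. It is a face of $\sigma_0$, so $(e,0)\in(\operatorname{dir}\rho)^\perp$. By (7), $\rho$ is not vertical, and hence $\rho\ne\sigma_0$. By (6), $\dim\rho\ge d-1$. Therefore $\dim\rho=d-1$.

**Balancing at $\rho$.** Near $P$, each maximal cell $\sigma\supseteq\rho$ coincides with $P+\operatorname{dir}\rho+\mathbb R_{\ge0}\,\mathbf r_\sigma$ for some vector $\mathbf r_\sigma\notin\operatorname{dir}\rho$. By Theorem 2.2, these vectors can be scaled so that their sum is zero modulo $\operatorname{dir}\rho$.

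If $\sigma$ is vertical, then $\mathbf r_\sigma$ is a multiple of $\mathbf u$ modulo $\operatorname{dir}\rho$, and by (7) it is a positive multiple. There is at least one such cell, namely $\sigma_0$. So the sum of the $\mathbf r_\sigma$ over the cells that are not vertical is a nonzero multiple of $\mathbf u$ modulo $\operatorname{dir}\rho$.

These cells cannot all have the same direction space, since that space would then contain $\mathbf u$. Choose two of them, $\sigma_1$ and $\sigma_2$, with different direction spaces. Both spaces contain $\operatorname{dir}\rho$ as a hyperplane, so $\operatorname{dir}\sigma_1\cap\operatorname{dir}\sigma_2=\operatorname{dir}\rho$. Taking orthogonal complements gives

$$(e,0)\in(\operatorname{dir}\rho)^\perp=(\operatorname{dir}\sigma_1)^\perp+(\operatorname{dir}\sigma_2)^\perp .\qquad∎$$

**Remark 4.5.** Removing $a$ polynomials of support $\tau$ leaves a system of $2^{O_\tau(a)}$ polynomials of support $\tau-1$, and $\kappa(1,a,b)=2^{O(a)}$. This gives the bounds in Remark 1.8.

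## 5 Products of Simple Polynomials

Fix $k,c,\tau$, and put
$$K=\kappa\big(\tau,\,c(k+1),\,0\big).$$
Extending the field does not change the transcendence degree of a set of polynomials, so we assume that $\mathbb F$ is algebraically closed.

### 5.1 The Edges of an Eliminant

Let $T_1,\dots,T_r$, with $1\le r\le k$, be products of $(c,\tau)$-simple polynomials. Suppose that $\mathbf x=(\mathbf w,\mathbf z)$, where $\mathbf w=(w_1,\dots,w_r)$, and that the $T_i$ are algebraically independent over $\mathbb F(\mathbf z)$.

Then $\mathbf z,T_1,\dots,T_r$ is a transcendence basis of $\mathbb F(\mathbf x)$. So for each $\ell\in[r]$ there is an irreducible polynomial $E_\ell(\mathbf z,\mathbf U,Y)$ over $\mathbb F$, of positive degree in $Y$, such that

$$E_\ell(\mathbf z,T_1,\dots,T_r,w_\ell)=0 .$$

**Lemma 5.1.** *Suppose that an edge of the Newton polytope of $E_\ell$ has direction $(e,\mathbf 0,0)$, that is, its $\mathbf U$- and $Y$-coordinates are zero. Then $e$ has at most $K$ nonzero coordinates.*

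*Proof.* For each factor of each $T_i$, fix a sequence as in Definition 1.5. We may assume that no member of a sequence is zero, by deleting such a member and setting the corresponding variable $s_j$ to zero. Let $h_1,\dots,h_M$ be the concatenation of all these sequences.

Let $X$ be the graph of $h_1,\dots,h_M$ over $(\Omega^*)^n$, with coordinates $(\mathbf x,t_1,\dots,t_M)$. It has dimension $n$.

Each $T_i$ is a monomial in the $h_j$. Hence the map $(\mathbf z,T_1,\dots,T_r,w_\ell)$ is given on $X$ by a monomial map $\mu$ into $(\Omega^*)^{n+1}$. Let $A$ be its matrix of exponents. The closure of $\mu(X)$ has dimension $n$, so it is the hypersurface $E_\ell=0$.

By Theorem 2.3 and Corollary 2.5, the set $A(\operatorname{Trop}X)$ contains the normal cone of the given edge. This cone has dimension $n$, and its direction space is $(e,\mathbf 0,0)^\perp$. As there are only finitely many cells, some maximal cell $\sigma$ of $\operatorname{Trop}X$ satisfies
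$$A(\operatorname{dir}\sigma)=(e,\mathbf 0,0)^\perp .$$
The map $A$ leaves the $\mathbf z$-coordinates unchanged. So the projection of $\operatorname{dir}\sigma$ to these coordinates is the hyperplane $e^\perp$, which has dimension $n-r-1$.

Since $\dim\sigma=n$, we can add $r+1$ coordinates to $\mathbf z$ so that the projection to the resulting set is injective on $\sigma$. At most $r+1$ of the added coordinates are among the $t_j$. Let $J\subseteq[M]$ be the union of the sequences to which they belong. Then $|J|\le c(k+1)$.

Let $X_J$ be the graph of $(h_j)_{j\in J}$ over $(\Omega^*)^n$. It is the zero set of $|J|$ polynomials of the form $t_j-\Phi_j(\mathbf x,\mathbf t)$, each of $\mathbf z$-support at most $\tau$.

The projection of $\sigma$ to the coordinates $(\mathbf x,\mathbf t_J)$ is a polyhedron of dimension $n$ in $\operatorname{Trop}X_J$. The function $\langle e,\cdot\rangle$ of the $\mathbf z$-coordinates is constant on it. So $e$, padded with zeros, is a normal of $X_J$. Proposition 4.2, with $B$ the set of $\mathbf z$-variables, completes the proof. ∎

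### 5.2 Preserving Algebraic Relations

*Proof of Theorem 1.6.* Renumber so that $T_1,\dots,T_r$ is a transcendence basis of $\mathbb F(T_1,\dots,T_m)$. If $r=0$, then all the $T_i$ are constants and there is nothing to prove.

Otherwise, complete $T_1,\dots,T_r$ to a transcendence basis of $\mathbb F(\mathbf x)$ by adding $n-r$ of the variables. Call these variables $\mathbf z$. Let $\mathbf w$ be the remaining $r$ variables, and let $S$ be their index set. We are now in the setting of Section 5.1. Write $\mathbf z(\mathbf y)$ for the tuple of monomials that $G_S$ substitutes for $\mathbf z$.

**The leading coefficients survive.** Let $A_\ell(\mathbf z,\mathbf U)$ be the leading coefficient of $E_\ell$ as a polynomial in $Y$. Let $C_\ell(\mathbf z)$ be the coefficient of the lexicographically largest $\mathbf U$-monomial of $A_\ell$.

The Newton polytope of $C_\ell$ is a translate of a face of the Newton polytope of $E_\ell$. On this face the $\mathbf U$- and $Y$-coordinates are constant. By Lemmas 5.1 and 3.2, $C_\ell(\mathbf z(\mathbf y))\neq0$. Consequently

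$$A_\ell(\mathbf z(\mathbf y),\mathbf U)\ne0\qquad\text{for all }\ell\in[r].\tag{8}$$

**Independence survives.** The subring $R=\mathbb F[\mathbf z,T_1,\dots,T_r]$ of $\mathbb F[\mathbf x]$ is a polynomial ring in the listed generators. Let $\mathbb L$ be an algebraic closure of $\mathbb F(\mathbf y,\mathbf U)$. Define $\psi:R\to\mathbb L$ by
$$\mathbf z\mapsto\mathbf z(\mathbf y),\qquad T_i\mapsto U_i .$$
Put $\alpha=\prod_\ell A_\ell(\mathbf z,T_1,\dots,T_r)\in R$. By (8) we have $\psi(\alpha)\ne0$, so $\psi$ extends to $R[1/\alpha]$.

The equation $E_\ell(\mathbf z,T_1,\dots,T_r,w_\ell)=0$ shows that each $w_\ell$ is integral over $R[1/\alpha]$. Hence $\mathbb F[\mathbf x][1/\alpha]$ is an integral extension of $R[1/\alpha]$. A homomorphism into an algebraically closed field extends over every integral extension, so $\psi$ extends to $\mathbb F[\mathbf x][1/\alpha]$. Setting $\mathbf w^*=\psi(\mathbf w)\in\mathbb L^r$, we obtain

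$$T_i(\mathbf w^*,\mathbf z(\mathbf y))=U_i\qquad(i=1,\dots,r).$$

Suppose that $H\big(G_S(T_1),\dots,G_S(T_r)\big)=0$ for some $H\in\mathbb F[\mathbf U]$. Substituting $\mathbf w=\mathbf w^*$ gives $H(\mathbf U)=0$. So $G_S(T_1),\dots,G_S(T_r)$ are algebraically independent, and the theorem follows from Lemma 2.1. ∎

### 5.3 The Hitting Set

*Proof of Theorem 1.4.* Let $F=T_1+\dots+T_k$ be a nonzero polynomial of degree at most $D$ in $\Sigma^{[k]}\Pi\Sigma M_\tau$. The $T_i$ are products of $(1,\tau)$-simple polynomials, and their transcendence degree is at most $k$. By Theorem 1.6, $G_S(F)\ne0$ for some $S$ of size at most $k$.

The polynomial $G_S(F)$ has at most $K+k$ variables, and its degree in each is at most $2nD$. So it is nonzero at some point of any grid with $2nD+1$ values per coordinate.

Take the images of such a grid under all the maps $G_S$ with $|S|\le k$. This set hits $F$. It has at most $(n+1)^k(2nD+1)^{K+k}$ points, and each point is computed with $\operatorname{poly}(n,K)$ field operations. ∎

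The proof used only that $F$ lies in the algebra generated by the products. It therefore gives the following as well.

**Corollary 5.2.** *Fix $k,c,\tau$. Over every field, there is an explicit hitting set of size $\operatorname{poly}(n,D)$ for the polynomials of degree at most $D$ of the form $C(T_1,\dots,T_m)$. Here $C$ is an arbitrary polynomial, and the $T_i$ are products of $(c,\tau)$-simple polynomials whose transcendence degree is at most $k$.*

## 6 Future Work and Open Problems

Our bound in Theorem 1.7 is a tower of exponentials, and we have no reason to think it is tight. A bound polynomial in $a$ and $\tau$ would give quasi-polynomial hitting sets when the top fan-in and the support are both polylogarithmic.

We do not solve the case of arbitrary sparse factors, even for $k=2$. Section 5 uses bounded support only to control the normals of graphs of boundedly many factors. For general sparse polynomials, one would like to show that these normals come from a small set of directions determined by the monomials. Our differencing argument does not show this, because a monomial with many variables need not miss any block.

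Finally, it would be interesting to allow the factors in (1) to be sums of $k$ products themselves, and to continue in this way to every constant depth. The normals are then no longer sparse, as $x_1\cdots x_n-1$ shows, so the induction would need a different invariant.
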